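\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Complete Ionization of Finite-Range Potentials by Laser Fields of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider a quantum particle in $\R^3$ that is bound by a potential of finite range and driven by a time-periodic electric field in the dipole approximation. We prove that ionization is complete for every square-integrable potential of compact support and every nonzero field given by a trigonometric polynomial of mean zero. The strength, frequency and polarization of the field are arbitrary, and no Fermi Golden Rule condition is assumed. There are no Floquet bound states, every state is asymptotically free, and localized states decay like $t^{-3/2}$. The proof regards the potential as a moving source of radiation and shows that, at complex times, this source outruns any state that it could bind.

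\tableofcontents

\section{Physical Background and the Equation of Motion}\label{sec:intro}
An electron bound in a potential well and exposed to a laser can absorb any number of photons, so one expects it to escape eventually. In weak fields this is the prediction of Fermi's Golden Rule. In strong fields the matter is less clear. The rate of ionization may decrease as the intensity grows, an effect known as stabilization \cite{Gav}, and one may ask whether it vanishes exactly for some strength and frequency. We show that this never happens for wells of finite range, which are the usual models of negative ions.

In suitable units the wave function obeys
\begin{equation}\label{eq:length}
i\partial_t\Psi_t=\big(-\Delta+V(y)+\cE(t)\cdot y\big)\Psi_t,\qquad y\in\R^3 .
\end{equation}
The electric field $\cE$ has period $T=2\pi/\omega$ and mean zero. Ionization is called \emph{complete} if, for every $\Psi_0\in L^2(\R^3)$, the probability of finding the electron in any fixed ball tends to $0$ as $t\to\infty$. The main obstruction is a \emph{Floquet bound state}, that is, a nonzero square-integrable solution which is periodic up to a phase.

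Let $q$ be the periodic solution of $\ddot q=2\cE$ with mean zero. The function
\[
u_t(y):=\exp\Big(\frac i2\dot q(t)\cdot y+\frac i4\int_0^t|\dot q(s)|^2ds\Big)\Psi_t(y)
\]
has the same modulus as $\Psi_t$ and solves
\begin{equation}\label{eq:velocity}
i\partial_tu_t=\big(-\Delta+i\dot q(t)\cdot\nabla+V\big)u_t .
\end{equation}
As usual, solutions of \eqref{eq:length} are defined through \eqref{eq:velocity}. In the Kramers--Henneberger frame \cite{Hen}, $\psi_t(x):=u_t(x-q(t))$, the equation becomes
\begin{equation}\label{eq:KH}
i\partial_t\psi_t=\big(-\Delta+V(x-q(t))\big)\psi_t .
\end{equation}
The field has disappeared, and the well now moves along the closed orbit $q(t)$.

Earlier rigorous work falls into four groups.
\begin{itemize}
\item \emph{Weak fields.} Bound states turn into resonances, and they decay if a Golden Rule condition holds; see \cite{Y82,GY,SW,MS}.
\item \emph{Results modulo bound states.} For time-periodic potentials, scattering theory \cite{Y77} and decay estimates \cite{GJY,Go} are available on the orthogonal complement of the Floquet bound states, under spectral assumptions. These works do not decide whether such states exist.
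\item \emph{Localized forcing of arbitrary strength.} Complete ionization is known for point interactions with generic periodic coupling \cite{CCLR,CDFM}, for a class of compactly supported potentials and forcings \cite{CCL}, and for hydrogen with a class of compactly supported radial forcings \cite{CLT}.
\item \emph{Dipole fields of arbitrary strength.} Costin, Lebowitz and Stucchio \cite{CLS} proved complete ionization for a $\delta$-potential on the line, when $\cE$ is a trigonometric polynomial.
\end{itemize}
The last result is the closest to ours. For Eq.~\eqref{eq:length} with a field of arbitrary strength, we know of no proof of complete ionization for a binding potential other than a point interaction. We settle this problem for all square-integrable potentials of finite range in three dimensions.

The theme of a moving source that must radiate comes from the analysis of Cherenkov friction by Fr\"ohlich and Gang \cite{FG}. They study a source moving through a Bose gas. A slow source carries a cloud of the medium along with it. A supersonic source cannot do so, because it resonates with free waves and the resulting Golden Rule term has a definite sign. The remaining terms are controlled by a memory kernel that decays like $t^{-3/2}$. A similar picture applies to \eqref{eq:KH}, in which $V(x-q(t))\psi_t$ is the moving source and a Floquet bound state is its cloud.

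In \cite{FG} the coupling is weak, the source is explicit, and a nondegeneracy condition on its Fourier transform is assumed. Here the source contains the unknown, and nondegeneracy has to be proved. We do this by continuing the motion to complex times, where the speed and the excursion of the well become as large as we please. Complex times appear in this subject in \cite{Kel,CLS}. We combine them with exponentials whose wave vectors are complex and nearly null, as in inverse problems \cite{SU} and in the study of non-scattering potentials \cite{BPS}.

Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}, and reduces it to four lemmas. Its two statements are proved in Sections \ref{sec:one} and \ref{sec:two}. The lemmas are proved in Sections \ref{sec:FGR}--\ref{sec:closed} and Appendix \ref{app:UC}; the decisive one is in Section \ref{sec:closed}.

\medskip
\textit{Notations}: For $k,k'\in\C^3$, the product $k\cdot k'$ is bilinear, and $k^2:=k\cdot k$. Scalar products in Hilbert spaces are antilinear in the first argument. We set $\hat h(k):=\int e^{-ik\cdot x}h(x)\,dx$. The circle $\T:=\R/T\mathbb Z$ carries the normalized measure, and $\cK:=L^2(\T;L^2(\R^3))$. The Fourier coefficients of a periodic function are
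\[
h_n:=\frac1T\int_0^Te^{in\omega t}h(t)\,dt,\qquad\text{so that}\qquad h(t)=\sum_nh_ne^{-in\omega t}.
\]
Constants $C$ may depend on $V$ and $\cE$.

\section{The Main Result and the Strategy of Its Proof}\label{sec:main}
We make two assumptions.
\begin{itemize}
\item[(A)] $V\in L^2(\R^3)$ is real and vanishes for $|y|>R$, for some $R<\infty$.
\item[(B)] $\cE:\R\to\R^3$ is $T$-periodic, has mean zero, is not identically zero, and extends to an entire function.
\end{itemize}
Assumption (A) allows Coulomb singularities, several centers and any number of bound states. Assumption (B) holds for every nonzero real trigonometric polynomial without constant term. This includes monochromatic light of linear, circular or elliptic polarization. It implies that $q$ is entire and not constant.

The operator in \eqref{eq:velocity} is self-adjoint on $H^2(\R^3)$ and depends smoothly on $t$. It therefore generates a unitary propagator $U(t,s)$, and solutions with data in $H^2$ are continuous in $H^2$; see \cite[Section X.12]{RS}. For $V=0$ the propagator is
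\begin{equation}\label{eq:U0}
(U_0(t,s)\phi)(y)=(e^{i(t-s)\Delta}\phi)\big(y+q(t)-q(s)\big).
\end{equation}

\begin{theorem}\label{thm:main}
Under Assumptions (A) and (B), ionization is complete. More precisely:
\begin{itemize}
\item[(1)] There is a constant $C$ such that, for all $\Psi_0\in L^1\cap L^2$ and $t\ge0$,
\begin{equation}\label{eq:decay}
\|\Psi_t\|_{L^2+L^\infty}\le C(1+t)^{-3/2}\big(\|\Psi_0\|_1+\|\Psi_0\|_2\big).
\end{equation}
For every $\Psi_0\in L^2$ and every $r<\infty$, one has $\int_{|y|\le r}|\Psi_t|^2dy\to0$ as $t\to\infty$.
\item[(2)] The strong limit $W:=\lim_{t\to\infty}U_0(0,t)U(t,0)$ exists on all of $L^2(\R^3)$. It is unitary, and $WU(T,0)=e^{iT\Delta}W$. In particular, $U(T,0)$ has purely absolutely continuous spectrum, and there are no Floquet bound states.
\end{itemize}
\end{theorem}

\begin{remark}\rm
The theorem applies to the Coulomb potential cut off at any radius. It does not apply to the uncut Coulomb potential, because our proof uses the finite range in an essential way. We do not settle the problem for hydrogen, nor for general non-analytic fields. We also obtain no explicit bound on $C$, which must be large when the lifetime of a bound state is long.
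\end{remark}

\begin{remark}\rm
Finite range and periodic time dependence do not by themselves force ionization. Let $\varphi>0$ be a ground state of $-\Delta+V_0$ with energy $E<0$, where $V_0\in C_c^\infty$. Take $S=\cos(\omega t)S_0(x)$ with $0\ne S_0\in C_c^\infty$ real, and solve
\[
\partial_t\varrho+2\operatorname{div}(\varrho\nabla S)=0,\qquad \varrho|_{t=0}=\varphi^2 .
\]
Then $\varrho$ is positive and periodic, and it equals $\varphi^2$ off the support of $S_0$. The function $e^{-iEt+iS}\sqrt\varrho$ is a Floquet bound state of the real, compactly supported potential $E-\partial_tS-|\nabla S|^2+\Delta\sqrt\varrho/\sqrt\varrho$, which depends on $t$ if $\omega$ is large. A proof of Theorem \ref{thm:main} must therefore use that the well in \eqref{eq:KH} is translated rigidly.
\end{remark}

We now describe the proof. Write
\[
V=ab,\qquad b:=|V|^{1/2},\qquad a:=Jb,\qquad J:=\sgn V .
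\]
Then $a,b\in L^2\cap L^4$. Define the memory kernel
\[
K(t,s):=b\,U_0(t,t-s)\,a,\qquad s>0 ,
\]
which is $T$-periodic in $t$. The free dispersive estimates from $L^{4/3}$ to $L^4$ and from $L^1$ to $L^\infty$ give
\begin{equation}\label{eq:kappa}
\|K(t,s)\|\le C\kappa(s),\qquad\kappa(s):=\min\{s^{-3/4},s^{-3/2}\}.
\end{equation}
If $u_0\in H^2$, Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
u_t=U_0(t,0)u_0-i\int_0^tU_0(t,t')\,a\,G(t')\,dt',\qquad G(t):=bu_t .
\end{equation}
Multiplying by $b$, we obtain a closed equation,
\begin{equation}\label{eq:volterra}
G(t)+i\int_0^tK(t,t-t')G(t')\,dt'=bU_0(t,0)u_0 .
\end{equation}
Its behavior at large times is governed by the operators
\[
(B(\lambda)g)(t):=i\int_0^\infty e^{i\lambda s}K(t,s)g(t-s)\,ds,\qquad g\in\cK,\quad\im\lambda\ge0 .
\]
Since $\kappa$ is integrable, these operators are bounded on $\cK$ and norm-continuous in $\lambda$. The theorem rests on the following proposition.

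\begin{proposition}\label{prop:inv}
The operator $1+B(\lambda)$ is invertible on $\cK$ for every $\lambda$ with $\im\lambda\ge0$.
\end{proposition}

To see what has to be excluded, suppose that
\begin{equation}\label{eq:hom}
g+B(\lambda)g=0,\qquad g\in\cK .
\end{equation}
Put $f:=ag$, and let $\Phi(t,x):=f(t,x-q(t))$ be the corresponding moving source. It emits into \emph{channels} $n\in\mathbb Z$ with energies $\lambda_n:=\lambda+n\omega$. The amplitudes are the entire functions
\begin{equation}\label{eq:Fn}
F_n(k):=\widehat{\Phi_n}(k)=\frac1T\int_0^T\!\!\int e^{in\omega t}e^{-ik\cdot(y+q(t))}f(t,y)\,dy\,dt ,
\end{equation}
and the complexified resonance sets are
\[
\Sigma_n:=\{k\in\C^3:\ k^2=\lambda_n\}.
\]
For real $\lambda$, the channel $n$ is called open if $\lambda_n>0$, and closed otherwise.

The first step is an exact form of the Golden Rule. A source that sustains itself cannot emit into any open channel.

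\begin{lemma}\label{lem:FGR}
Assume \eqref{eq:hom}. If $\im\lambda>0$, then $g=0$. If $\lambda$ is real, then $F_n$ vanishes on $\Sigma_n$ whenever $\lambda_n>0$.
\end{lemma}

The second step shows that the source, seen from the well, can be continued to all complex times.

\begin{lemma}\label{lem:entire}
For $\im\lambda\ge0$, the operator $B(\lambda)$ is compact. Every solution of \eqref{eq:hom} satisfies $\sum_ne^{\sigma|n|}\|g_n\|_2<\infty$ for all $\sigma>0$.
\end{lemma}

The third step is the heart of the paper. It concerns an arbitrary source of finite range moving along $q$.

\begin{lemma}\label{lem:closed}
Let $\lambda\in\R$, and let $f=\sum_nf_ne^{-in\omega t}$, where $f_n\in L^1(\R^3)$ vanishes for $|y|>R$ and $\sum_ne^{\sigma|n|}\|f_n\|_1<\infty$ for all $\sigma>0$. Define $F_n$ by \eqref{eq:Fn}, and let $m\in\mathbb Z$. If $F_n$ vanishes on $\Sigma_n$ for all $n>m$, then $F_m$ vanishes on $\Sigma_m$.
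\end{lemma}

The idea is as follows. If the channels $n>m$ are empty, the frequencies of the cloud surrounding the orbit are bounded from above. The cloud therefore stays where it is as $\im t\to+\infty$. The well, on the other hand, has an excursion of size at least $e^{\omega\im t}$, and it leaves the cloud behind. This resembles supersonic motion. The lemma is false for a well at rest.

Once all channels are empty, the wave function has compact support, and unique continuation applies.

\begin{lemma}\label{lem:UC}
Assume \eqref{eq:hom} with $\lambda\in\R$. If $F_n$ vanishes on $\Sigma_n$ for every $n\in\mathbb Z$, then $g=0$.
\end{lemma}

\section{Proof of Proposition \ref{prop:inv} and of Statement (1) in Theorem \ref{thm:main}}\label{sec:one}
By Lemma \ref{lem:entire} and the Fredholm alternative, it is enough to show that \eqref{eq:hom} implies $g=0$. For $\im\lambda>0$ this is contained in Lemma \ref{lem:FGR}.

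Let $\lambda$ be real. By Lemma \ref{lem:FGR}, $F_n$ vanishes on $\Sigma_n$ for all large $n$. Since $\|f_n\|_1\le\|a\|_2\|g_n\|_2$, Lemma \ref{lem:entire} shows that $f=ag$ satisfies the hypotheses of Lemma \ref{lem:closed}. By downward induction, $F_n$ vanishes on $\Sigma_n$ for every $n$. Lemma \ref{lem:UC} now gives $g=0$. This proves Proposition \ref{prop:inv}. \qed

\subsection{Proof of Statement (1)}
We use the following version of Wiener's lemma, which is proved in Appendix \ref{app:wiener}.

\begin{lemma}\label{lem:wiener}
Let $\mathsf K_j$, $j\ge0$, be operators on a Hilbert space with $\|\mathsf K_j\|\le C(1+j)^{-3/2}$. Put $\mathsf K(z):=\sum_j\mathsf K_jz^j$, and suppose that $1+\mathsf K(z)$ is invertible for all $|z|\le1$. Then
\[
(1+\mathsf K(z))^{-1}=\sum_{j\ge0}\mathsf S_jz^j,\qquad\text{with}\quad\|\mathsf S_j\|\le C'(1+j)^{-3/2}.
\]
\end{lemma}

Translations preserve $L^p$-norms. Hence the Strichartz estimate in $L^{8/3}_tL^4_y$ holds for $U_0$. By H\"older's inequality and duality, for every interval $I$ of length at most $T$ and every $s$,
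\begin{equation}\label{eq:str}
\|bU_0(\cdot,s)\phi\|_{L^2(I;L^2)}\le C\|\phi\|_2,\qquad
\Big\|\int_IU_0(s,t)\,a\,h(t)\,dt\Big\|_2\le C\|h\|_{L^2(I;L^2)} .
\end{equation}

Let $u_0\in H^2\cap L^1$ with $\|u_0\|_1+\|u_0\|_2\le1$. Identify $\cK$ with $L^2([0,T);L^2)$, and put
\[
G^{(j)}(t):=G(jT+t),\qquad D^{(j)}(t):=bU_0(jT+t,0)u_0,\qquad 0\le t<T .
\]
Then \eqref{eq:volterra} becomes
\begin{equation}\label{eq:rec}
G^{(j)}+\sum_{l=0}^j\mathsf K_{j-l}G^{(l)}=D^{(j)},
\end{equation}
where
\[
(\mathsf K_jh)(t):=i\int_0^T\mathbf 1(jT+t>t')\,K(t,jT+t-t')\,h(t')\,dt' .
\]
Schur's test and \eqref{eq:kappa} give $\|\mathsf K_j\|\le C(1+j)^{-3/2}$. We also have $\|D^{(j)}\|\le C(1+j)^{-3/2}$, by \eqref{eq:str} for $j=0$ and by the dispersive estimate for $j\ge1$.

For $z=e^{i\lambda T}$ with $\im\lambda\ge0$, the substitution $s=jT+t-t'$ shows that
\[
\mathsf K(z)=e^{-i\lambda t}B(\lambda)e^{i\lambda t},
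\]
where the exponentials act by multiplication on $[0,T)$. By Proposition \ref{prop:inv}, $1+\mathsf K(z)$ is invertible for $0<|z|\le1$. It is also invertible at $z=0$. Indeed,
\[
\|e^{-\mu t}\mathsf K_0e^{\mu t}\|\le C\int_0^\infty e^{-\mu s}\kappa(s)\,ds<1\qquad\text{for large }\mu .
\]
Thus Lemma \ref{lem:wiener} applies, and the unique solution of \eqref{eq:rec} is $G^{(j)}=\sum_{l\le j}\mathsf S_{j-l}D^{(l)}$. Since
\begin{equation}\label{eq:conv}
\sum_{l=0}^j(1+j-l)^{-3/2}(1+l)^{-3/2}\le C(1+j)^{-3/2},
\end{equation}
we conclude that
\begin{equation}\label{eq:Gdecay}
\|G^{(j)}\|\le C(1+j)^{-3/2}.
\end{equation}

Now let $jT\le t<(j+1)T$ with $j\ge2$, and return to \eqref{eq:duhamel}. The free term is $O(t^{-3/2})$ in $L^\infty$. For $l\le j-2$, the interval $[lT,(l+1)T)$ contributes a function whose $L^\infty$-norm is at most $C(j-l-1)^{-3/2}\|G^{(l)}\|$. By \eqref{eq:conv} and \eqref{eq:Gdecay}, these contributions add up to $O(t^{-3/2})$. By \eqref{eq:str} and \eqref{eq:Gdecay}, the last two intervals contribute $O(t^{-3/2})$ in $L^2$. For $t\le2T$ we simply use unitarity.

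As $|\Psi_t|=|u_t|$, this proves \eqref{eq:decay} for $u_0\in H^2\cap L^1$. The estimate extends to $L^1\cap L^2$ by density. The last assertion of Statement (1) follows from \eqref{eq:decay}, unitarity, and the density of $L^1\cap L^2$ in $L^2$. \qed

\section{The State of the Electron as $t\to\infty$: Proof of Statement (2) of Theorem \ref{thm:main}}\label{sec:two}
For $u_0\in H^2\cap L^1$, Eq.~\eqref{eq:duhamel} gives
\[
U_0(0,t)U(t,0)u_0=u_0-i\int_0^tU_0(0,t')\,a\,G(t')\,dt' .
\]
By \eqref{eq:str}, any part of the $j$-th period contributes at most $C\|G^{(j)}\|$ to the $L^2$-norm. These bounds are summable by \eqref{eq:Gdecay}, so the limit $Wu_0$ exists. By density it exists for all $u_0\in L^2$, and $W$ is an isometry.

For $\phi\in H^2\cap L^1$ we have
\[
\|VU_0(t,0)\phi\|_2\le Ct^{-3/2}\|V\|_2\|\phi\|_1 .
\]
By Cook's argument, $U(0,t)U_0(t,0)$ also converges strongly. Its limit is the inverse of $W$, so $W$ is unitary. Finally, periodicity yields
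\[
WU(T,0)=\lim_{t\to\infty}U_0(T,t+T)U(t+T,0)=U_0(T,0)W ,
\]
and $U_0(T,0)=e^{iT\Delta}$ by \eqref{eq:U0}. \qed

\section{Proof of Lemma \ref{lem:FGR}}\label{sec:FGR}
Let $\lambda\in\R$ and $\epsilon>0$. First let $g\in\cK$ be any bounded function, so that $f=ag\in\cK$. We change variables to $x=y+q(t)$, use \eqref{eq:U0}, and apply Plancherel's theorem in $t$ and $x$. This gives
\[
\langle Jg,B(\lambda+i\epsilon)g\rangle=(2\pi)^{-3}\sum_n\int_{\R^3}\frac{|F_n(k)|^2}{k^2-\lambda_n-i\epsilon}\,dk .
\]
All terms have nonnegative imaginary part. Hence, for every $n$,
\begin{equation}\label{eq:flux}
\im\langle Jg,B(\lambda+i\epsilon)g\rangle\ge(2\pi)^{-3}\int_{\R^3}\frac{\epsilon\,|F_n(k)|^2}{(k^2-\lambda_n)^2+\epsilon^2}\,dk .
\end{equation}
Since $\sup_{k\in\R^3}|F_n(k)|\le\|a\|_2\|g\|$, both sides are continuous in $g$. Thus \eqref{eq:flux} holds for all $g\in\cK$.

Suppose that $B(\lambda+i\epsilon)g=-g$. The left side of \eqref{eq:flux} vanishes, because $\langle Jg,g\rangle$ is real. All $F_n$ are then zero, so $ag=0$ and $g=-B(\lambda+i\epsilon)g=0$.

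Suppose next that $B(\lambda)g=-g$. The left side of \eqref{eq:flux} tends to zero as $\epsilon\to0$. If $\lambda_n>0$, the right side tends to a positive multiple of the integral of $|F_n|^2$ over the real sphere $|k|^2=\lambda_n$. So $F_n$ vanishes on that sphere.

To pass to $\Sigma_n$, take a real orthonormal basis $e_1,e_2,e_3$ and put $\zeta:=\frac12(e_1+ie_2)$. Then $\zeta^2=\bar\zeta^{\,2}=0$ and $2\zeta\cdot\bar\zeta=1$. Define
\begin{equation}\label{eq:kn}
k_n(\tau,\xi):=\tau\zeta+\xi e_3+\frac{\lambda_n-\xi^2}{\tau}\,\bar\zeta,\qquad\tau\in\C\setminus\{0\},\quad\xi\in\C .
\end{equation}
Since $(\tau\zeta+\xi e_3+\tau'\bar\zeta)^2=\tau\tau'+\xi^2$, these points form a dense subset of $\Sigma_n$, whatever the sign of $\lambda_n$. If $\xi$ is real and $|\tau|^2=\lambda_n-\xi^2>0$, then $k_n(\tau,\xi)$ lies on the real sphere. By analyticity, first in $\tau$ and then in $\xi$, the function $F_n(k_n(\tau,\xi))$ vanishes identically. \qed

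\section{Proof of Lemma \ref{lem:entire}}\label{sec:entire}
Put $d:=q(t)-q(t-s)$. The integral kernel of $U_0(t,t-s)$ is $(4\pi is)^{-3/2}e^{i(y-y'+d)^2/4s}$. Expanding the square, we find
\begin{equation}\label{eq:factor}
K(t,s)=e^{id^2/4s}\;e^{id\cdot y/2s}\,\big(b\,e^{is\Delta}a\big)\,e^{-id\cdot y/2s}.
\end{equation}
We use this formula to define $K(t,s)$ for complex $t$.

On any strip $|\im t|\le\sigma$ we have $|d|\le C_\sigma\min\{s,1\}$. Since $a$ and $b$ are supported in $|y|\le R$, the three exponential factors in \eqref{eq:factor} are bounded, uniformly in $s>0$. Hence $K(t,s)$ is entire in $t$, and $\|K(t,s)\|\le C_\sigma\kappa(s)$ on the strip. It follows that
\[
(B_wg)(t):=i\int_0^\infty e^{i\lambda s}K(t+w,s)g(t-s)\,ds,\qquad w\in\C ,
\]
is an entire family of bounded operators on $\cK$, with $B_0=B(\lambda)$.

If the integral is restricted to $\delta\le s\le1/\delta$, the resulting operator has a kernel on $(\T\times\R^3)^2$ bounded by $C_{\delta,w}\,b(y)b(y')$. It is therefore Hilbert--Schmidt. The remainder tends to zero in norm as $\delta\to0$. So every $B_w$ is compact.

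The rest of the proof is the argument of Combes--Thomas and O'Connor (see \cite[Sections XIII.10--11]{RS}), applied to the time translations $(S_rg)(t):=g(t+r)$. For real $r$,
\[
B_{w+r}=S_rB_wS_{-r}.
\]
Fix $\nu\ne0$. By the analytic Fredholm theorem, the set of $w$ for which $\nu-B_w$ is not invertible is either discrete or all of $\C$. This set is invariant under real translations, so it is either empty or all of $\C$. Thus the nonzero spectrum of $B_w$ does not depend on $w$.

Let $g\ne0$ solve \eqref{eq:hom}, and let $P_w$ be the Riesz projection of $B_w$ at the eigenvalue $-1$. Then $P_w$ is entire in $w$ and has finite rank, and $P_r=S_rP_0S_{-r}$ for real $r$. Trigonometric polynomials with coefficients in $L^2(\R^3)$ are dense in $\cK$. Since $P_0$ has finite rank, it maps them onto its range. So $g=P_0h$ for some trigonometric polynomial $h$, and
\[
S_rg=P_rS_rh,\qquad r\in\R .
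\]
The right side extends to the entire $\cK$-valued function $P_wS_wh$. Its $n$-th Fourier coefficient equals $e^{-in\omega w}g_n$ for real $w$, and hence for all $w$. Therefore $e^{n\omega\im w}\|g_n\|_2\le\|P_wS_wh\|$ for all $n$ and $w$, which proves the lemma. \qed

\section{Proof of Lemma \ref{lem:closed}}\label{sec:closed}
Replacing $f$ by $e^{im\omega t}f$ and $\lambda$ by $\lambda_m$, we may assume that $m=0$. By hypothesis, $f(t,y)$ is entire in $t$ for almost every $y$, and
\begin{equation}\label{eq:fsup}
\int\sup_{|\im t|\le\sigma}|f(t,y)|\,dy<\infty\qquad\text{for every }\sigma .
\end{equation}

Since $q$ is real and not constant, $q_j\ne0$ for some $j\ge1$. The vectors $\zeta=\frac12(e_1+ie_2)$ obtained from all orthonormal bases span $\C^3$. We can therefore choose the basis so that $\zeta\cdot q_j\ne0$. Put $A:=\max_{t\in\R}|q(t)|$, and fix $\sigma>0$ so large that
\begin{equation}\label{eq:sigma}
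\tfrac14\big(|\zeta\cdot q_j|\,e^{j\omega\sigma}-A\big)\ge R+A+1 .
\end{equation}
Fix $\xi\in\C$, and let $k_n=k_n(\tau,\xi)\in\Sigma_n$ be as in \eqref{eq:kn}. We will show that
\begin{equation}\label{eq:goal}
|F_0(k_0(\tau,\xi))|\le Ce^{-|\tau|}\qquad\text{for all complex $\tau$ of large modulus.}
\end{equation}
In this section, constants may depend on $f$, $\lambda$, $\sigma$ and $\xi$, but not on $\tau$.

The bound \eqref{eq:goal} implies the lemma. Indeed, $\tau\mapsto F_0(k_0(\tau,\xi))$ is holomorphic on $\C\setminus\{0\}$. By \eqref{eq:goal}, its singularity at $\infty$ is removable and is a zero of infinite order. So this function vanishes identically. Since $\xi$ is arbitrary, $F_0$ vanishes on a dense subset of $\Sigma_0$, and hence on $\Sigma_0$.

\subsection{A generating function for the amplitudes}
The parametrization \eqref{eq:kn} is useful because it is affine in $n$:
\[
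k_n=k_0+n\omega\,\bar\zeta/\tau .
\]
Consequently,
\begin{equation}\label{eq:theta}
e^{in\omega t}e^{-ik_n\cdot(y+q(t))}=e^{in\omega\theta}e^{-ik_0\cdot(y+q(t))},\qquad
\theta:=t-\frac{\bar\zeta\cdot(y+q(t))}{\tau}.
\end{equation}
We take $\theta$ as a new time variable.

Let $|y|\le R$ and $|\im\theta|<\sigma+1$. For $|\tau|$ large enough, uniformly in $y$ and $\theta$, the map $t\mapsto\theta+\tau^{-1}\bar\zeta\cdot(y+q(t))$ sends the disc $|t-\theta|\le1$ into itself and has Lipschitz constant at most $\frac12$ there. Its fixed point $t(\theta,y)$ is holomorphic in $\theta$ and continuous in $y$. It satisfies
\begin{equation}\label{eq:fixed}
t(\theta+T,y)=t(\theta,y)+T,\qquad|t(\theta,y)-\theta|\le C/|\tau|,\qquad|\partial_\theta t(\theta,y)|\le2 .
\end{equation}
Define
\begin{equation}\label{eq:M}
M(\theta):=\int_{|y|\le R}e^{-ik_0\cdot(y+q(t(\theta,y)))}\,f(t(\theta,y),y)\,\partial_\theta t(\theta,y)\,dy .
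\end{equation}
By \eqref{eq:fsup} and \eqref{eq:fixed}, $M$ is holomorphic and $T$-periodic on the strip $|\im\theta|<\sigma+1$.

For almost every $y$, the integrand in \eqref{eq:Fn} is entire and $T$-periodic in $t$. By Cauchy's theorem, we may replace the interval $[0,T]$ in \eqref{eq:Fn} by the path $\theta\mapsto t(\theta,y)$, $0\le\theta\le T$. Together with \eqref{eq:theta} and Fubini's theorem, this gives
\[
F_n(k_n)=\frac1T\int_0^Te^{in\omega\theta}M(\theta)\,d\theta\qquad\text{for all }n\in\mathbb Z .
\]
By hypothesis, these coefficients vanish for $n>0$. Hence
\begin{equation}\label{eq:hardy}
M=\sum_{n\ge0}F_{-n}(k_{-n})\,z^n,\qquad z:=e^{i\omega\theta}.
\end{equation}
Thus $M$ extends to a holomorphic function of $z$ in a neighborhood of the closed unit disc. Its value at $z=0$ is $F_0(k_0)$.

\subsection{Two bounds on the generating function}
We have $k_0=\tau\zeta+O(1)$ and $|\zeta|\le1$. By \eqref{eq:fixed}, the quantity $\tau\zeta\cdot\big(q(t(\theta,y))-q(\theta)\big)$ is bounded uniformly in $\tau$, $\theta$ and $y$. Therefore \eqref{eq:M} and \eqref{eq:fsup} give
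\begin{equation}\label{eq:bound1}
|M(\theta)|\le C\exp\big(R|\tau|+h(\theta)\big),\qquad h(\theta):=\im\big(\tau\,\zeta\cdot q(\theta)\big),
\end{equation}
for $|\im\theta|\le\sigma$. This bound expresses that the source is located near $q(\theta)$.

For real $\theta$ we have $|h(\theta)|\le A|\tau|$. By \eqref{eq:hardy} and the maximum principle,
\begin{equation}\label{eq:bound2}
|M(\theta)|\le C\exp\big((R+A)|\tau|\big)\qquad\text{for }\im\theta\ge0 .
\end{equation}
This bound expresses that the cloud remains near the real orbit.

On the line $\im\theta=\sigma$ we use \eqref{eq:bound1} where $h<0$, and \eqref{eq:bound2} elsewhere. With $h_-:=\max\{-h,0\}$, we obtain
\[
\log|M(\theta)|\le C+(R+A)|\tau|-h_-(\theta).
\]
This line corresponds to the circle $|z|=e^{-\omega\sigma}$, and $\log|M|$ is subharmonic in $z$. Hence
\begin{equation}\label{eq:jensen}
\log|F_0(k_0)|\le C+(R+A)|\tau|-\frac1T\int_0^Th_-(r+i\sigma)\,dr .
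\end{equation}

It remains to bound the last integral from below. Since $q$ has mean zero, so does the real function $r\mapsto h(r+i\sigma)$. Its $j$-th Fourier coefficient is
\[
\frac1{2i}\Big(\tau\,\zeta\cdot q_j\,e^{j\omega\sigma}-\overline{\tau\,\zeta\cdot q_{-j}}\;e^{-j\omega\sigma}\Big),
\]
and $|\zeta\cdot q_{-j}|\le A$. Using \eqref{eq:sigma}, we find
\begin{align*}
\frac1T\int_0^Th_-(r+i\sigma)\,dr&=\frac1{2T}\int_0^T|h(r+i\sigma)|\,dr\\
&\ge\frac{|\tau|}4\big(|\zeta\cdot q_j|\,e^{j\omega\sigma}-A\big)\ge(R+A+1)|\tau| .
\end{align*}
Inserting this into \eqref{eq:jensen} proves \eqref{eq:goal}, and with it Lemma \ref{lem:closed}. \qed

\appendix
\section{Proof of Lemma \ref{lem:UC}}\label{app:UC}
Define
\[
\psi(t):=-i\int_0^\infty e^{i\lambda s}e^{is\Delta}\Phi(t-s)\,ds .
\]
By the dispersive estimates, this integral converges in $L^2(\T;L^4+L^\infty)$. Eq.~\eqref{eq:hom} says that $g(t,y)=b(y)\psi(t,y+q(t))$. The Fourier coefficient $\psi_n$ is the convolution of $\Phi_n$ with $-e^{i\sqrt{\lambda_n}|x|}/(4\pi|x|)$, which is a fundamental solution of $\lambda_n+\Delta$. Each $\Phi_n$ is supported in the ball $|x|\le R+A$, where $A=\max_{t\in\R}|q(t)|$.

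\emph{Compact support.} The function $F_n$ vanishes on $\Sigma_n$, and the gradient of $k^2$ vanishes only at $k=0$. Hence $F_n(k)/(\lambda_n-k^2)$ is holomorphic on $\C^3\setminus\{0\}$. By Hartogs' theorem it is entire.

We now use \cite[Theorem 7.3.2]{Ho}. It states that, for a nonzero polynomial $P$ and a compactly supported distribution $\phi$, the equation $P(D)v=\phi$ has a compactly supported solution if and only if $\hat\phi/P$ is entire. The supports of $v$ and $\phi$ then have the same convex hull. A compactly supported solution equals the convolution of $\phi$ with any fundamental solution. It follows that every $\psi_n$ is supported in $|x|\le R+A$. So $\psi$ is supported there as well, and
\[
(i\partial_t+\lambda+\Delta)\psi=\Phi .
\]

\emph{Unique continuation.} We use an exponentially weighted estimate in the spirit of Kenig and Sogge \cite{KS}. For $\mu>0$, put $\psi^\mu:=e^{\mu x_1}\psi$ and $\Phi^\mu:=e^{\mu x_1}\Phi$. In this paragraph $k_1$ denotes the first component of $k\in\R^3$. Then
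\[
(i\partial_t+\Lambda(k))\widehat{\psi^\mu}=\widehat{\Phi^\mu},\qquad\Lambda(k):=\lambda+\mu^2-k^2-2i\mu k_1 .
\]
For $k_1\ne0$ this ordinary differential equation has a unique periodic solution. Therefore
\begin{equation}\label{eq:faddeev}
\psi^\mu(t)=\int_\R E_\mu(s)\,\Phi^\mu(t-s)\,ds ,
\end{equation}
where $E_\mu(s)$ is the Fourier multiplier with symbol $-i\,\sgn(s)\,\mathbf 1(sk_1<0)\,e^{is\Lambda(k)}$.

This symbol is bounded by $1$. Up to a factor of modulus one, the kernel of $E_\mu(s)$ is the product of the free two-dimensional kernel and
\[
\frac1{2\pi}\int_{sk_1<0}e^{ik_1x_1-isk_1^2}\,e^{-2\mu|sk_1|}\,dk_1 .
\]
By van der Corput's lemma, this integral is at most $C|s|^{-1/2}$, uniformly in $\mu$. It is also at most $C(\mu|s|)^{-1}$. By interpolation with the $L^2$-bound, we get
\[
\|E_\mu(s)\|_{L^{4/3}\to L^4}\le C|s|^{-3/4},\qquad\|E_\mu(s)\|_{L^1\to L^\infty}\le C\mu^{-1}s^{-2}.
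\]
These bounds also justify \eqref{eq:faddeev}. The integral converges in $L^2(\T;L^4+L^\infty)$. If it is restricted to $|s|\le L$, its Fourier transform differs from $\widehat{\psi^\mu}(t,k)$ by a term of modulus $e^{-2\mu L|k_1|}|\widehat{\psi^\mu}(t\pm L,k)|$, which tends to zero as a tempered distribution when $L\to\infty$.

Finally, let $g^\mu(t,x):=e^{\mu x_1}g(t,x-q(t))$. This function belongs to $\cK$, because $g$ has compact support. We have $g^\mu=b(\cdot-q(t))\psi^\mu$ and $\Phi^\mu=a(\cdot-q(t))g^\mu$. By \eqref{eq:faddeev}, H\"older's inequality and Minkowski's inequality,
\[
\|g^\mu\|\le C\int_\R\min\{|s|^{-3/4},\mu^{-1}s^{-2}\}\,ds\;\|g^\mu\|\le C\mu^{-1/5}\|g^\mu\| .
\]
Taking $\mu$ large, we conclude that $g=0$. \qed

\section{Proof of Lemma \ref{lem:wiener}}\label{app:wiener}
The theorem of Bochner and Phillips \cite{BP} states the following. If an absolutely convergent Fourier series with coefficients in a unital Banach algebra is invertible at every point of the circle, then its inverse has an absolutely convergent Fourier series.

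The function $\mathsf S(z):=(1+\mathsf K(z))^{-1}$ is holomorphic in the open unit disc and continuous on its closure. Hence $\mathsf S(z)=\sum_{j\ge0}\mathsf S_jz^j$, and the numbers $s_j:=\|\mathsf S_j\|$ are summable. Comparing coefficients in the identity $z\mathsf S'=-\mathsf S\,(z\mathsf K')\,\mathsf S$, we obtain
\[
js_j\le C\sum_{\alpha+\beta+\gamma=j}s_\alpha\,(1+\beta)^{-1/2}\,s_\gamma .
\]
Let $j\ge1$ and $m_j:=\max_{l\le j}(1+l)^{3/2}s_l$. The terms with $\beta\ge j/3$ contribute at most $Cj^{-1/2}$. In every other term, $\alpha\ge j/3$ or $\gamma\ge j/3$. These terms contribute at most
\[
Cm_j\,j^{-3/2}\sum_{\beta\le j}(1+\beta)^{-1/2}\le Cm_j/j .
\]
Thus $(1+j)^{3/2}s_j\le C+Cj^{-1/2}m_j$. For large $j$ the last term is at most $m_j/2$, so $m_j\le\max\{m_{j-1},2C\}$. Hence the sequence $m_j$ is bounded. \qed

\end{document}
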